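# Virtually CAT(0) groups need not be CAT(0)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite aspherical 2-complex that has a nonpositively curved double cover, but whose fundamental group acts geometrically on no CAT(0) space. So being CAT(0) is not a commensurability invariant, which answers a question of Piggott, Ruane and Walsh. We give closed aspherical manifolds with the same property in every dimension $n\ge4$. For $n\ge5$ the double cover has a smooth Riemannian metric of nonpositive sectional curvature. For $n\ge 5$ we also determine exactly which patterns of CAT(0) and non-CAT(0) intermediate covers can occur in a finite regular covering.

## 1. Introduction

A group is *CAT(0)* if it acts geometrically (properly, cocompactly and by isometries) on a proper CAT(0) space. Piggott, Ruane and Walsh proved that $\operatorname{Aut}(F_2)$ is CAT(0) by extending the action of an index-two subgroup on a CAT(0) 2-complex. They asked whether being CAT(0) is an invariant of abstract commensurability [PRW, Question 1]. Equivalently:

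> If $G$ has a CAT(0) subgroup of finite index, must $G$ be CAT(0)?

**Previous results.** The answer is yes for virtually abelian groups, virtually free groups [KPS] and virtual surface groups [Ke]. It is also yes for fundamental groups of closed aspherical 3-manifolds, by geometrization and the work of Leeb [L] and Kapovich–Leeb [KL1]. In October 2026, Andrew, Hughes and Valiunas [AHV] proved it for finite extensions of centreless CAT(0) Leary–Minasyan groups, and recorded the general question as a long-standing open problem.

In the negative direction, being CAT(0) was known not to be a quasi-isometry invariant [KL2]. Examples of Bestvina, Kleiner and Sageev show that a finite extension need not act geometrically on the *same* space; see [PRW, Remark 1].

**New results.** We show that the answer is no, even for torsion-free groups and even in the setting of [PRW]. *Nonpositively curved* means locally CAT(0).

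**Theorem A.** *There is a finite aspherical 2-complex $K$ such that a double cover of $K$ has a nonpositively curved piecewise Euclidean metric, but $\pi_1K$ is not a CAT(0) group.*

**Theorem B.** *For every $n\ge4$ there is a closed aspherical $n$-manifold that has a nonpositively curved double cover, but whose fundamental group is not CAT(0). For $n\ge5$ the manifold can be taken smooth, and the metric on the double cover can be taken Riemannian.*

**Theorem C.** *Let $Q$ be a finite group, and let $\mathcal F$ be a nonempty family of subgroups closed under conjugation and under taking subgroups. For every $n\ge5$ there is a closed connected smooth $n$-manifold $M$ with a free smooth $Q$-action such that, for each $P\le Q$:*

1. *if $P\in\mathcal F$, then $M/P$ has a Riemannian metric of nonpositive sectional curvature;*
2. *if $P\notin\mathcal F$, then $\pi_1(M/P)$ is not a CAT(0) group.*

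By the positive results above, the dimensions $2$ in Theorem A and $4$ in Theorem B cannot be lowered. The closure conditions in Theorem C are clearly necessary. The negative conclusions exclude CAT(0) spaces of every dimension, and they do not assume that the action is faithful.

**Method.** If a subgroup of index $m$ in $G$ acts geometrically on a CAT(0) space $X$, then $G$ acts properly by semisimple isometries on $X^m$. So any obstruction must use cocompactness. Passing to $X^m$ adds squared translation lengths, and therefore preserves linear relations among them. We use cocompactness to obtain two *nonlinear* constraints: an inequality in §3 and a quadratic identity in §5. We combine each with linear relations to get a system that has solutions, but no symmetric solution.

The inequality is a relative of Crisp's angle-sum obstruction in dimension two [C]. It is also related to the six-sector obstruction of [O], which likewise compares a disc made of sectors with a geodesic filling. The construction in §4 is a coordinate version of Hu's relative form [H] of Gromov's hyperbolization [G]. The twisted product metrics in §6 are modelled on those used for graph manifolds [L].

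## 2. Standard facts

Let a group act geometrically on a proper CAT(0) space $X$, and put $|g|=\inf_x d(x,gx)$. The first three facts come from [BH, II.6.2, II.6.8–6.10 and II.7.1].

**(F1)** The translation length $|g|$ is invariant under conjugation and is positive if $g$ has infinite order. For $k\ge0$ and $o\in X$ we have $|g^k|=k|g|$ and
$$k|g|\le d(o,g^ko)\le k|g|+O(1).$$

**(F2)** A free abelian subgroup $\Lambda$ of finite rank acts as a lattice of translations on a flat in $X$. Hence
$$(g\mid h)=\tfrac12\big(|gh|^2-|g|^2-|h|^2\big)$$
extends to an inner product on $\Lambda\otimes\mathbb R$.

**(F3)** If $z$ has infinite order, then $g\mapsto(g\mid z)$ is a homomorphism from the centralizer of $z$ to $\mathbb R$. Indeed, $(g\mid z)/|z|$ is the amount by which $g$ translates the line factor of $\operatorname{Min}(z)$.

We also use gluing with tubes [BH, II.11.13]. The spaces here may be disconnected.

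**(F4)** Let $Y$ and $A$ be compact and nonpositively curved. Attach $A\times[-1,1]$ to $Y$ by locally isometric embeddings of its two ends. The result is nonpositively curved.

Locally this is a gluing along convex subsets. Consequently a locally convex subspace $Y_1\subset Y$ remains locally convex. So does the union of $Y_1$ with any whole components of the tube whose ends both lie in $Y_1$.

Finally, compact connected nonpositively curved spaces are aspherical. Their closed connected locally convex subspaces are $\pi_1$-injective and lift to convex subsets of the universal cover [BH, II.4.1 and II.4.14].

## 3. A two-dimensional example

### The complex

For $i\in\mathbb Z/6$, take a torus $T_i=\mathbb R^2/\mathbb Z^2$ with coordinate circles labelled $v_i$ and $v_{i+1}$. Take one more torus $T_*$ with coordinate circles $p$ and $q$. Identify circles that have the same label, and identify all the base points. Call the result $L$.

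Put $e_i=v_i^{-1}v_{i+1}$, represented by a diagonal of $T_i$. Form $K_0$ from $L$ by attaching nine cylinders. Their ends are attached, at constant speed, along the following pairs of straight loops:
$$
\begin{gathered}
(e_2,e_0),\quad(e_3,e_0),\quad(e_5,e_0),\quad(e_1,e_0^2),\quad(e_4,e_0^2),\\
(p,v_0),\quad(q,v_3),\quad(pq,e_0^3),\quad(pq^{-1},e_0^3).
\end{gathered}\tag{1}
$$
Form $K$ from $K_0$ by attaching a tenth cylinder along $(v_0,v_3)$.

Let $K'$ consist of two copies of $K_0$ and two cylinders, which join $v_0$ in each copy to $v_3$ in the other. This is a connected double cover of $K$.

**Proposition 3.1.** *$K'$ has a nonpositively curved piecewise Euclidean metric.*

*Proof.* Put flat metrics on the tori of $L$ with the following squared lengths.

| loop | $v_0$ | $v_1$ | $v_2$ | $v_3$ | $v_4$ | $v_5$ | $p$ | $q$ |
|---|---|---|---|---|---|---|---|---|
| squared length | 33 | 15 | 1 | 3 | 1 | 15 | 33 | 3 |

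Make $T_1,T_2,T_3,T_4$ and $T_*$ rectangular. In $T_5$ and $T_0$, let the two coordinate vectors have inner product $22$. This is possible because $22^2<33\cdot15$.

We check that every embedded cycle in the link of the base point has length at least $2\pi$. The torus $T_*$ contributes a separate circle of length $2\pi$. The rest of the link has vertices $v_i^\pm$. If $\theta_i$ is the angle between the coordinate vectors of $T_i$, then $v_i^\varepsilon$ and $v_{i+1}^{\varepsilon'}$ are joined by an edge of length $\theta_i$ when $\varepsilon=\varepsilon'$, and $\pi-\theta_i$ otherwise.

Project an embedded cycle to the hexagon with vertex set $\mathbb Z/6$. There are three cases.

- The image is the whole hexagon. Then the cycle contains four edges of length $\pi/2$.
- The image is a single edge. Then the cycle is the link in one torus and has length $2\pi$.
- The image is a longer arc. Choose a vertex of the cycle over each end of the arc. The two edges of the cycle at such a vertex have total length $\pi$, and these four edges are distinct.

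So $L$ is nonpositively curved [BH, II.5.2 and II.5.6]. Straight loops in the tori are local geodesics, because in a graph of girth at least $2\pi$ the ends of an embedded arc of length $\pi$ are at distance $\pi$.

The squared lengths of $e_0,\dots,e_5$ are $4,16,4,4,16,4$. For example, that of $e_0$ is $33+15-44$. The loops $pq^{\pm1}$ have squared length $36$. Thus the two loops in each pair of (1) have equal length, and (F4) gives a nonpositively curved metric on $K_0$. In this metric $(v_0,v_3)$ have lengths $(\sqrt{33},\sqrt3)$.

Now shift the metrics on the $T_i$ by three places, and exchange the lengths of $p$ and $q$. The lengths of the $e_i$ and of $pq^{\pm1}$ do not change. We obtain a second nonpositively curved metric on $K_0$, in which $(v_0,v_3)$ have lengths $(\sqrt3,\sqrt{33})$. Use one metric on each copy of $K_0$ in $K'$, and apply (F4) to the last two cylinders. ∎

It follows that $K$ is aspherical, that $G=\pi_1K$ is torsion-free, and that the seven tori are $\pi_1$-injective.

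### The obstruction

A subset of a CAT(0) space is *quasiconvex* if all geodesics between its points stay within a fixed distance of it. We prove slightly more than Theorem A needs, for use in §4.

**Proposition 3.2.** *Suppose that a group containing $G$ acts geometrically on a proper CAT(0) space $X$, and let $o\in X$. Then the orbit $Go$ is not quasiconvex.*

*Proof.* Put $c=|e_0|>0$. The cylinders make each pair in (1) conjugate, so
$$|e_0|+|e_1|+|e_2|=|e_3|+|e_4|+|e_5|=4c.\tag{2}$$
The parallelogram law gives
$$|v_0|^2+|v_3|^2=|p|^2+|q|^2=\tfrac12\big(|pq|^2+|pq^{-1}|^2\big)=9c^2 .$$
The tenth cylinder gives $|v_0|=|v_3|$. Hence
$$|v_0|+|v_3|=3\sqrt2\,c>4c.\tag{3}$$
Assuming that $Go$ is quasiconvex, we shall prove that $|v_0|+|v_3|\le4c$. Below, all bounds are independent of the integer $k\ge1$.

*Step 1: a loop whose fillings all contain a fixed cell.* Choose a finite cell structure on $K$ in which each $T_i$ consists of two triangles with edges $v_i,v_{i+1},e_i$. Identify $G$ with the set of lifts of the base point to the universal cover $\widetilde K$.

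The points $v_i^{k-j}v_{i+1}^j$, for $0\le j\le k$, lie along a path of $e_i$-edges from $v_i^k$ to $v_{i+1}^k$. These six paths form a loop $\lambda_k$. It bounds the sum of the six large triangles with corners $1,v_i^k,v_{i+1}^k$, each lying in a plane that covers $T_i$. In this 2-chain, the cell $\tau$ with vertices $1,v_0,v_1$ has coefficient $\pm1$.

Since $\widetilde K$ is contractible and 2-dimensional, it has no nonzero cellular 2-cycles. So *every* 2-chain with boundary $\lambda_k$ involves $\tau$.

*Step 2: a geodesic passing near $o$.* Let $g_0=v_0^k,\ g_1,\dots,g_{6k}=g_0$ be the vertices of $\lambda_k$. We claim that some geodesic $[g_0o,g_jo]$ passes within a bounded distance of $o$.

Choose an integer $m$ larger than the lengths of all these geodesics. Divide the $j$-th one into $m$ equal parts by points $y_{j,0},\dots,y_{j,m}$. Then $d(y_{j,l},y_{j,l+1})\le1$. By convexity of the metric,
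$$d(y_{j,l},y_{j+1,l})\le d(g_jo,g_{j+1}o)\le\max_i d(o,e_io).$$
By quasiconvexity, choose $h_{j,l}\in G$ with $d(h_{j,l}o,y_{j,l})$ bounded. Take $h_{j,m}=g_j$, and take $h_{j,l}=g_0$ on the other three sides of the grid.

By properness, neighbouring elements of this grid can be joined in $\widetilde K$ by edge paths of bounded length. Use the edges of $\lambda_k$ on the side $l=m$, and constant paths on the other three sides. Each square of the grid now gives an edge loop of bounded length. There are finitely many such loops modulo $G$, so each bounds a 2-chain supported within a bounded distance of it.

The sum of these chains has boundary $\lambda_k$, so it involves $\tau$. Thus some $h_{j,l}$ is within a bounded distance of $1$ in $\widetilde K$. The corresponding point $y_{j,l}$ is within a bounded distance of $o$, as claimed.

*Step 3: the inequality.* Write $x_0=v_0^ko$, $x_3=v_3^ko$ and $y=g_jo$, with $j$ as in Step 2. Then
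$$d(x_0,o)+d(o,y)\le d(x_0,y)+O(1).$$
Since $d(o,x_3)\le d(o,y)+d(y,x_3)$, we obtain
$$k\big(|v_0|+|v_3|\big)\le d(x_0,o)+d(o,x_3)\le d(x_0,y)+d(y,x_3)+O(1).$$
The vertex $g_j$ lies on one of the two halves of $\lambda_k$ between $v_0^k$ and $v_3^k$. Cutting that half at its corners and at $g_j$ gives at most four paths, each labelled by a power of one $e_i$. By (F1) and (2),
$$d(x_0,y)+d(y,x_3)\le4ck+O(1).$$
Dividing by $k$ and letting $k\to\infty$ contradicts (3). ∎

**Proof of Theorem A.** Orbits of a cocompact action are quasiconvex. So $G$ is not CAT(0) by Proposition 3.2, while $K'$ is nonpositively curved by Proposition 3.1. ∎

## 4. A closed aspherical 4-manifold

Triangulate $K$ by simplices that are affine in its tori and cylinders. A simplexwise linear map $K\to\mathbb R^4$ with vertices in general position embeds every vertex star, since two simplices with a common vertex have at most five vertices between them. Take the regular neighbourhood induced by this immersion, and double it. This gives a closed PL 4-manifold $W\supset K$.

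Triangulate $W$ so that a linear subdivision of $K$ is a full subcomplex. The lifted simplices of $K'$ are Euclidean in the metric of Proposition 3.1. They are locally convex, because links in $K'$ have girth at least $2\pi$.

Let $S$ be the set of simplices of $W$ that meet $K$ but are not contained in $K$, ordered by inclusion. For $\sigma\in S$, the intersection $\sigma\cap K$ is a single simplex. Define
$$
Y=\Big\{(x,t)\in K\times[-1,1]^S:\ \text{the }\sigma\text{ with }|t_\sigma|<1\text{ form a chain, and each contains }x\Big\}.
$$
The empty chain is allowed. This is a finite complex whose cells are products of simplices with cubes. It is connected, since each coordinate $t_\sigma$ can be moved from $1$ to $-1$ over a point of $\sigma\cap K$. It retracts onto $K=K\times\{(1,\dots,1)\}$, so $G\le\pi_1Y$.

**Lemma 4.1.** *$Y$ is a closed 4-manifold.*

*Proof.* Let $\Omega$ be the set of $(x,u)\in K\times[0,\infty)^S$ for which the support of $u$ is a chain of simplices containing $x$. Subdivide $W$ barycentrically, leaving $K$ unchanged, and write $b_\sigma$ for the barycentre of $\sigma$. The simplices of this subdivision that meet $K$ are those of $K$ and the joins $\tau*b_{\sigma_0}*\dots*b_{\sigma_j}$, where $\sigma_0<\dots<\sigma_j$ in $S$ and $\tau$ is a face of $\sigma_0\cap K$. Therefore
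$$(x,u)\longmapsto\frac{x+\sum u_\sigma b_\sigma}{1+\sum u_\sigma}$$
is a homeomorphism from $\Omega$ onto the open star of $K$ in the subdivision. So $\Omega$ is a 4-manifold without boundary.

For $\varepsilon\in\{\pm1\}^S$, consider the open subset of $Y$ where $t_\sigma\ne-\varepsilon_\sigma$ for every $\sigma$. The substitution $u_\sigma=1-\varepsilon_\sigma t_\sigma$ identifies it with the open subset of $\Omega$ where every $u_\sigma<2$. These sets cover $Y$. ∎

Let $Y'\subset K'\times[-1,1]^S$ be the connected double cover of $Y$ pulled back from $K'\to K$. Give its cells their product Euclidean metrics.

**Lemma 4.2.** *$Y'$ is nonpositively curved, and $K'$ is locally convex in $Y'$.*

*Proof.* Let $C_\sigma\subset K'$ be the preimage of $\sigma\cap K$. It is a disjoint union of two simplices, so it is locally convex. Call a pair $(J,U)$ *admissible* if:

- $J$ is a locally convex subcomplex of $K'$;
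- $U$ is a downward closed subset of $S$;
- $C_\sigma\subset J$ for every $\sigma\in U$.

Define $Y(J,U)\subset J\times[-1,1]^U$ by the same rule as $Y'$: the $\sigma$ with $|t_\sigma|<1$ form a chain, and $x\in C_\sigma$ for each of them.

We prove two statements by induction on $|U|$. First, $Y(J,U)$ is nonpositively curved. Second, for every admissible $(J_1,U_1)\subset(J,U)$ and every $\varepsilon\in\{\pm1\}^{U\setminus U_1}$, the subspace $Y(J_1,U_1)\times\{\varepsilon\}$ is locally convex in $Y(J,U)$. Both are clear for $U=\emptyset$.

Let $\sigma$ be maximal in $U$, and put $U^-=U\setminus\{\sigma\}$. Then
$$Y(J,U)=\big(Y(J,U^-)\times\{\pm1\}\big)\cup\big(A\times[-1,1]\big),$$
where
$$A=Y(C_\sigma,S_{<\sigma})\times\{\pm1\}^{U^-\setminus S_{<\sigma}}.$$
By induction, $A$ is a disjoint union of closed locally convex subspaces of $Y(J,U^-)$. So (F4) gives the first statement.

If $\sigma\notin U_1$, then $Y(J_1,U_1)\times\{\varepsilon\}$ is a locally convex subspace of one copy of $Y(J,U^-)$. If $\sigma\in U_1$, it consists of the two copies of $Y(J_1,U_1\setminus\{\sigma\})\times\{\varepsilon\}$, together with whole components of the tube whose ends lie in these copies. In both cases the remark after (F4) gives the second statement.

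Now take $(J,U)=(K',S)$ and $(J_1,U_1)=(K',\emptyset)$. ∎

Let $\widetilde Y$ be the CAT(0) universal cover of $Y'$. Let $C\subset\widetilde Y$ be a component of the preimage of $K'$. It is convex, and $\pi_1K'$ acts cocompactly on it.

**Lemma 4.3.** *Quasigeodesics in $\widetilde Y$ with endpoints in $C$ stay within a distance of $C$ that depends only on their quasigeodesic constants.*

*Proof.* Fix $\ell$ larger than the diameter of every simplex of $K'$.

We first show that no geodesic of length $\ell$ lies at constant distance $1$ from $C$. Put $u_\sigma=1-t_\sigma$. The Euclidean norm $\|u\|$ is a 1-Lipschitz function on $\widetilde Y$. Scaling $u$ to zero deformation retracts the component of $\{\|u\|<2\}$ containing $C$ onto $C$, along paths of length $\|u\|$. So $d(\cdot,C)=\|u\|$ on that component.

Along a geodesic at constant distance $1$ from $C$, the vector $u$ is piecewise affine and has constant norm. Hence it is constant. Some $u_\sigma$ then lies in $(0,2)$, so the coordinate $x$ stays in one simplex of $C_\sigma$. Such a geodesic has length less than $\ell$.

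Let $\pi$ be nearest-point projection to $C$. Suppose that $d(y_1,C)=d(y_2,C)=1$ and $d(\pi y_1,\pi y_2)=\ell$. Then $d(y_1,y_2)\ge\ell$, and we claim that the inequality is strict. Otherwise both $[y_1,y_2]$ and $[\pi y_1,\pi y_2]$ realize the distance between the segments $[y_i,\pi y_i]$. The resulting quadrilateral has four angles that are at least right angles, so it bounds a flat rectangle [BH, II.2.11]. The projection maps $[y_1,y_2]$ isometrically onto the opposite side. So $[y_1,y_2]$ lies at constant distance $1$ from $C$, a contradiction.

By cocompactness, there is $\delta>0$ such that $d(y_1,y_2)\ge\ell+\delta$ for all such pairs.

Now suppose that $d(y_i,C)\ge R\ge1$ and $d(\pi y_1,\pi y_2)=\ell$. Project the $y_i$ to the closed $R$-neighbourhood of $C$, which is convex. Convexity of the distance between the two perpendiculars to $C$ then gives
$$d(y_1,y_2)\ge\ell+\delta R.$$
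Consider a path of length $\Lambda$ that stays at distance at least $R$ from $C$. Cut it each time its projection has moved distance $\ell$ from the previous cut. Each complete piece has length at least $\delta R$. So the projections of its endpoints are at most $\ell(1+\Lambda/(\delta R))$ apart.

After a bounded change, a quasigeodesic is a path on which every subpath has length at most $\kappa\,d(\text{endpoints})+\kappa$, with $\kappa$ depending only on the constants [BH, III.H.1.11]. A maximal excursion outside the $R$-neighbourhood of $C$ therefore has length
$$\Lambda\le\kappa\Big(2R+\ell+\frac{\ell\Lambda}{\delta R}\Big)+\kappa .$$
Taking $R=\max(1,2\kappa\ell/\delta)$ bounds $\Lambda$. ∎

**Proof of Theorem B for $n=4$.** By Lemmas 4.1 and 4.2, $Y$ is a closed 4-manifold with a nonpositively curved double cover. In particular it is aspherical.

Suppose that $\pi_1Y$ acts geometrically on a CAT(0) space $X$. Then $\pi_1Y'$ acts geometrically on both $X$ and $\widetilde Y$. The resulting quasi-isometry takes an orbit of $\pi_1K'$ to within finite Hausdorff distance of $C$. By Lemma 4.3, this orbit is quasiconvex in $X$. Since $\pi_1K'$ has index two in $G$, the orbit of $G$ is also quasiconvex. This contradicts Proposition 3.2. ∎

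## 5. A quadratic identity for translation lengths

The Riemannian examples use a second obstruction, independent of §§3–4.

**Lemma 5.1.** *Let a torsion-free group $G$ act geometrically on a proper CAT(0) space $X$. Let $A$ and $B$ be finitely generated subgroups that commute elementwise. Suppose that the centralizer $Z$ of $AB$ is finitely generated and abelian. For $a\in A$ and $b\in B$, let $w$ be the orthogonal projection of $b$ to $Z\otimes\mathbb R$ in the Euclidean space $\langle a,b,Z\rangle\otimes\mathbb R$. Then*
$$(a\mid b)=(a\mid w).$$
*In particular, if $b$ is orthogonal to $Z$, then $|ab|^2=|a|^2+|b|^2$.*

For $Z=\langle z\rangle$ the identity reads $(a\mid b)(z\mid z)=(a\mid z)(b\mid z)$.

*Proof.* Choose $o$ in a flat on which $\langle a,b,Z\rangle$ acts by translations. Choose finite generating sets $S_A$ and $S_B$ of $A$ and $B$, put $S=S_A\cup S_B$, and choose $r\ge\max_{s\in S}d(o,so)$. Define
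$$X_B=\{x: d(x,sx)\le r\ \text{ for all } s\in S_B\},\qquad X_{AB}=\{x: d(x,sx)\le r\ \text{ for all } s\in S\}.$$

The set $X_{AB}$ lies within a bounded distance of $Zo$, by the usual argument for centralizers (compare [R]). Indeed, suppose that $Go$ is $D$-dense. If $x\in X_{AB}$ and $d(x,go)\le D$, then each $g^{-1}sg$ moves $o$ by at most $r+2D$. So the tuple $(g^{-1}sg)_{s\in S}$ has finitely many possible values. Elements $g$ giving the same tuple lie in the same coset $Zg$, which proves the assertion.

The set $X_B$ is closed and convex, contains $o$, and is invariant under $A$ and $Z$. Let $p_n$ be the projection of $b^no$ to $X_B$. Projection is 1-Lipschitz and $A$-equivariant, so for $s\in S_A$,
$$d(p_n,sp_n)\le d(b^no,sb^no)=d(o,so)\le r.$$
Thus $p_n\in X_{AB}$, and there are $z_n\in Z$ with $d(p_n,z_no)$ bounded. Since $d(o,p_n)\le n|b|$, a subsequence of $z_n/n$ converges to some $w'\in Z\otimes\mathbb R$.

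For $v\in\langle a,Z\rangle$ we have $v^no\in X_B$. The projection inequality [BH, II.2.4] gives
$$d(b^no,v^no)^2\ge d(b^no,p_n)^2+d(p_n,v^no)^2 .$$
Divide by $n^2$ and pass to the limit. In additive notation,
$$|b-v|^2\ge|b-w'|^2+|w'-v|^2,\qquad\text{that is,}\qquad(b-w'\mid w'-v)\ge0.$$
This holds for all integer multiples of $v$, so $(b-w'\mid v)=0$. Taking $v\in Z$ shows that $w'=w$. Taking $v=a$ completes the proof. ∎

The lemma already gives a very short counterexample, with torsion, which is the model for §6.

**Example 5.2.** Let $A=F(a,a')$ and $B=F(b,b')$ be free groups, and put
$$H=\big\langle A\times B\times\langle z\rangle,\ t\ \big|\ tat^{-1}=ab\big\rangle .$$
Let $\iota$ be the involution of $H$ that inverts $z$ and fixes the other generators. Then *$H$ is CAT(0), but $H\rtimes\langle\iota\rangle$ is not.*

To see the first claim, let $A\times B\times\langle z\rangle$ act on the product of the two Cayley trees and a line. Let $a,b,a',b',z$ translate the line by $1,-1,0,0,1$ respectively. This action is free and geometric, and $|a|^2=2=|ab|^2$. So $H$ is CAT(0) by (F4).

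For the second claim, note that $A\times B$ fixes only one vertex of the Bass–Serre tree, so its centralizer in $H$ is $\langle z\rangle$. In a geometric action of $H\rtimes\langle\iota\rangle$ we would have $(b\mid z)=(b\mid z^{-1})$, and hence $(b\mid z)=0$. Lemma 5.1, applied to $H$, would give $|ab|>|a|$. But $a$ and $ab$ are conjugate.

## 6. Riemannian examples

To each finite connected oriented graph $\Gamma$ with at least one edge, we associate a closed aspherical smooth 5-manifold $M(\Gamma)$. Loops and multiple edges are allowed. A *bridge* is an edge whose removal disconnects the graph.

**Theorem 6.1.** *For every $k\ge0$, the following are equivalent.*

1. *$\Gamma$ has no bridge.*
2. *$M(\Gamma)\times T^k$ has a Riemannian metric of nonpositive sectional curvature.*
3. *$\pi_1M(\Gamma)\times\mathbb Z^k$ is a CAT(0) group.*

### Three elementary facts

Write $S^1=\mathbb R/\mathbb Z$. Call a smooth metric on a compact manifold *good* if it has nonpositive sectional curvature and is a product near the boundary. Good metrics glue along isometries of boundary components. A manifold with a good metric is aspherical, and its boundary components are $\pi_1$-injective.

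**(a)** *A compact surface with nonempty boundary and $\chi<0$ has a good metric with any prescribed positive boundary lengths.* Start with a finite-area hyperbolic metric on the interior. In each cusp $dr^2+e^{-2r}du^2$, replace $e^{-r}$ by a smooth convex function that is eventually constant. Any sufficiently small positive constants are possible. Then truncate and rescale.

**(b)** *On a compact connected oriented surface, let $t_j\in S^1$ be positively oriented coordinates on the boundary circles. Forms $c_j\,dt_j$ on the collars, with constant coefficients, extend to a closed 1-form if $\sum c_j=0$.* This follows from the cohomology sequence of the pair.

**(c)** *Let $g$ be a good metric on $B$, and let $q$ be a positive definite quadratic form on $\mathbb R^m$. Let $\xi$ be a closed $\mathbb R^m$-valued 1-form on $B$ that is pulled back from $\partial B$ on a collar. Then $g+q(dp+\xi)$ is a good metric on $B\times T^m$,* where $p$ is the coordinate on $T^m$. Indeed, locally $\xi=dF$, and replacing $p$ by $p+F$ makes the metric a product.

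### The pieces

**The core.** Give a six-holed sphere $R$ a good metric with boundary lengths $1$. Attach three flat cylinders $U_i=S^1\times[-2,2]$, for $i=0,1,2$, to obtain a closed orientable surface $\Sigma$ of genus three. By (b), there is a closed 1-form $\alpha$ on $\Sigma$ that equals the length form of $S^1$ on $U_0$ and vanishes on $U_1\cup U_2$.

The three subsets $U_i\times U_0=T^2\times[-2,2]^2$ of $\Sigma\times\Sigma$ are disjoint. Let $s$ and $t$ be the circle coordinates from the first and second factors. Let $(r,u)$, with $u\in S^1$, be polar coordinates on the square. The product metric is
$$ds^2+dt^2+dr^2+(2\pi r)^2du^2.$$
In each of the three subsets, replace $\{r<1\}$ by $T^2\times[0,1)\times S^1$ with the metric
$$ds^2+dt^2+dr^2+f(r)^2du^2.$$
Here $f$ is smooth and convex, equals $1$ near $0$, and equals $2\pi r$ near $1$. Since $-f''/f\le0$, we obtain a compact 4-manifold $N$ with a good metric $g_N$. Its boundary consists of three tori $\partial_iN$, each with metric $ds^2+dt^2+du^2$. Note that $R\times\Sigma\subset N$.

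The *core* is $N\times S^1$, with last coordinate $\zeta$. For $x,y\in\mathbb R$, fact (c) gives it the good metric
$$g_{x,y}=g_N+\big(d\zeta+x\,\mathrm{pr}_1^*\alpha+y\,\mathrm{pr}_2^*\alpha\big)^2 .$$
The induced boundary metrics are
$$ds^2+dt^2+du^2+(d\zeta+x\,ds+y\,dt)^2\quad\text{on }\partial_0N\times S^1,\tag{4}$$
$$ds^2+dt^2+du^2+(d\zeta+y\,dt)^2\quad\text{on }\partial_1N\times S^1\text{ and }\partial_2N\times S^1.\tag{5}$$

**The cap.** Put $\rho(s,t)=(s,s-t)$, and let $\Delta=\{\pm I,\pm\rho\}\cong(\mathbb Z/2)^2$ act linearly on $T^2$. Let $O$ be a one-holed torus, and let $\widehat O\to O$ be a connected regular cover with deck group $\Delta$. The boundary of $O$ is a commutator, so $\Delta$ freely permutes the four boundary circles of $\widehat O$. The *cap* is
$$D=\big((\widehat O\times T^2)/\Delta\big)\times S^1 .$$
Let $\zeta$ be a coordinate on $\partial O$, let $p=(s,t)$ be the coordinate on $T^2$, and let $u$ be the coordinate on the last factor. Fix one boundary circle $\beta$ of $\widehat O$. This identifies $\partial D$ with $\beta\times T^2\times S^1$, so $\partial D$ has coordinates $s,t,u,\zeta$.

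Since $\widehat O$ is connected and $\rho(1,0)=(1,1)$,
$$\text{the loops }(1,0)\text{ and }(1,1)\text{ of the }(s,t)\text{-torus are freely homotopic in }D.\tag{6}$$

**Lemma 6.2.** *If $2xy+1+y^2=0$, then $D$ has a good metric that induces (4) on its boundary.*

*Proof.* Put $q(s,t)=s^2+t^2+(xs+yt)^2$. The hypothesis gives
$$q(s,t)=(1+x^2)s^2+(1+y^2)\,t(t-s),$$
so $q$ is $\Delta$-invariant. Put $h=(1+x^2+y^2)^{-1/2}$ and $w=h^2(x,y)$. Completing the square rewrites (4) as
$$h^2d\zeta^2+q(dp+w\,d\zeta)+du^2 .$$

We have $\sum_{\delta\in\Delta}\delta w=0$. By (b), there is a closed $\mathbb R^2$-valued 1-form $\xi$ on $\widehat O$ that equals $(\delta w)\,d\zeta$ near $\delta\beta$ for each $\delta\in\Delta$. Replace $\xi$ by $\frac14\sum_\delta\delta^{-1}\circ\delta^*\xi$. This preserves its boundary values and ensures that $\delta^*\xi=\delta\circ\xi$.

Let $g$ be the lift to $\widehat O$ of a good metric on $O$ with boundary metric $h^2d\zeta^2$. By (c), the metric $g+q(dp+\xi)+du^2$ is good. It is $\Delta$-invariant, so it descends to $D$. ∎

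**The manifold.** Glue $\partial D$ to $\partial_0N\times S^1$ by matching the coordinates $s,t,u,\zeta$. Call the result the *edge piece*. Take one copy for each edge of $\Gamma$.

For each vertex $v$, let $S_v$ be a compact oriented surface of genus one, with one boundary circle for each half-edge at $v$. Give each boundary circle a coordinate $t$, oriented positively for outgoing edges and negatively for incoming edges. The *vertex piece* is $S_v\times T^3$, with coordinates $s,u,\zeta$ on $T^3$.

For each edge, glue its copy of $\partial_1N\times S^1$ to the piece of its initial vertex, and its copy of $\partial_2N\times S^1$ to the piece of its terminal vertex. Always match coordinates. The result is $M(\Gamma)$.

Each core, cap and vertex piece has some good metric; for the cap, take $(x,y)=(-1,1)$. So $M(\Gamma)$ is a graph of aspherical spaces with $\pi_1$-injective attaching maps. It is therefore aspherical, and all its pieces are $\pi_1$-injective.

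### Proof of Theorem 6.1

**(1) ⇒ (2).** Every edge lies on an embedded cycle. A generic real linear combination of such cycles assigns a *nonzero* number $y_e$ to each edge $e$, with
$$\sum_{e\text{ leaving }v}y_e=\sum_{e\text{ entering }v}y_e\qquad\text{for every vertex }v.$$
Put $x_e=-(1+y_e^2)/(2y_e)$. Give the core of $e$ the metric $g_{x_e,y_e}$, and give its cap the metric of Lemma 6.2.

By (b), there is a closed form $\eta_v$ on $S_v$ that equals $y_e\,dt$ near each boundary circle belonging to $e$. Choose a good metric $g_v$ on $S_v$ with boundary metric $dt^2$. By (c),
$$g_v+ds^2+du^2+(d\zeta+\eta_v)^2$$
is a good metric on the vertex piece. Its boundary metrics are those in (5). So all the metrics glue. Finally, take the product with a flat $T^k$.

**(2) ⇒ (3).** This is the Cartan–Hadamard theorem.

**(3) ⇒ (1).** Suppose that $G=\pi_1M(\Gamma)\times\mathbb Z^k$ acts geometrically on a CAT(0) space, and that $e$ is a bridge. The group $G$ is torsion-free.

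The core of $e$ contains $R\times\Sigma\times S^1$, with fundamental group $A\times B\times\langle z\rangle$, where $A=\pi_1R$ and $B=\pi_1\Sigma$. This submanifold and its boundary components are $\pi_1$-injective in the core, as one sees by composing with the collapsing map $N\to\Sigma\times\Sigma$. Hence they are $\pi_1$-injective in $M(\Gamma)$.

Cutting along $\partial R\times\Sigma\times S^1$ gives a splitting of $\pi_1M(\Gamma)$ with $A\times B\times\langle z\rangle$ as a vertex group. In the Bass–Serre tree, the stabilizer of each edge at this vertex meets $A$ in a cyclic group. So $A$ fixes only this vertex, and its centralizer lies in the vertex group. Since $A$ and $B$ have trivial centre, the centralizer of $AB$ in $G$ is
$$Z=\langle z\rangle\times\mathbb Z^k .$$

Let $a\in A$ and $b\in B$ be the $s$-circle and the $t$-circle of the torus $T^2\times\{(2,0)\}\subset U_0\times U_0$, where we place the base point. This torus lies in $\partial R\times\Sigma$ and slides radially into $\partial_0N$. By (6), $a$ is conjugate to $ab$ in $G$, so
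$$|a|=|ab|.\tag{7}$$

Let $M_0\subset M(\Gamma)$ be the union of all the cores and vertex pieces. It is the product of a 4-manifold with the $\zeta$-circle. So $Z$ centralizes the image of $\pi_1M_0$.

In the core of any edge $e'$, the $t$-circles of all three boundary components are homotopic to the same loop $b_{e'}$ in the second factor of $R\times\Sigma$. For $e'=e$ this loop is $b$. The surface $S_v$ gives the relation
$$\sum_{e'\text{ leaving }v}[b_{e'}]=\sum_{e'\text{ entering }v}[b_{e'}]\qquad\text{in }H_1(M_0).$$
Sum these relations over the vertices on one side of the bridge. All other terms cancel, leaving $[b]=0$.

By (F3), $(b\mid w)=0$ for every $w\in Z$. Lemma 5.1 now gives $|ab|^2=|a|^2+|b|^2>|a|^2$, which contradicts (7). ∎

### Proofs of Theorems C and B

Given $Q$ and $\mathcal F$, form a graph whose oriented edges are labelled by elements of $Q$, as follows.

- Take a vertex $v_*$, with one loop labelled by each element of $Q$.
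- For each subgroup $H\notin\mathcal F$, take a vertex $v_H$, with one loop labelled by each element of $H$.
- Join $v_*$ to each $v_H$ by an edge labelled $1$.

For $P\le Q$, let $\Gamma_P$ be the cover of this graph with fibre $P\backslash Q$, in which an edge labelled $g$ leads from the sheet $Pq$ to the sheet $Pqg$. Then $Q$ acts freely on $\Gamma_{\{1\}}$, and the quotient by $P$ is $\Gamma_P$.

Build the manifolds $M(\Gamma_P)$ by pulling back the pieces and gluings from the base graph. Then $Q$ acts freely and smoothly on
$$M=M(\Gamma_{\{1\}})\times T^{n-5}$$
by permuting pieces, and $M/P=M(\Gamma_P)\times T^{n-5}$.

In $\Gamma_P$, every lift of a loop lies on a cycle. The part over $v_*$ is connected. The components of the part over $v_H$ correspond to the $H$-orbits in $P\backslash Q$. Each such component is joined to the part over $v_*$ by one edge for each point of the orbit.

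So $\Gamma_P$ is connected, and it has a bridge exactly when some $H\notin\mathcal F$ fixes a point of $P\backslash Q$. This says that $P$ contains a conjugate of such an $H$, which is equivalent to $P\notin\mathcal F$. Theorem C now follows from Theorem 6.1.

Taking $Q=\mathbb Z/2$ and $\mathcal F=\{\{1\}\}$ proves Theorem B for $n\ge5$. The case $n=4$ was proved in §4. ∎

## 7. Remaining questions

The metric on our 4-dimensional double cover is piecewise Euclidean, and we do not know a Riemannian example in dimension four. All our examples contain $\mathbb Z^2$, so they do not decide whether a hyperbolic group that is virtually CAT(0) must be CAT(0). We also do not know whether every finite extension of a cocompactly cubulated group is CAT(0).
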